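\documentclass[11pt]{amsart}
\usepackage{amsfonts,amssymb,amsmath}

\newcommand{\C}{{\mathbb C}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Qp}{{\Q_p}}
\newcommand{\Zp}{{\Z_p}}
\newcommand{\bQ}{{\overline\Q}}
\newcommand{\bQp}{{\overline\Q_p}}
\newcommand{\bZp}{{\overline\Z_p}}
\newcommand{\CB}{{\mathcal B}}
\newcommand{\CD}{{\mathcal D}}
\newcommand{\CE}{{\mathcal E}}
\newcommand{\CF}{{\mathcal F}}
\newcommand{\CH}{{\mathcal H}}
\newcommand{\CQ}{{\mathcal Q}}
\renewcommand{\O}{{\mathcal O}}
\newcommand{\grq}{{\mathfrak q}}
\newcommand{\cV}{{\check V}}
\newcommand{\eps}{{\epsilon}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Frac}{\mathrm{Frac}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\diag}{\mathrm{diag}}
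\newcommand{\mat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\numberwithin{equation}{subsection}
\newtheorem{lem}[subsubsection]{\bf Lemma}
\newtheorem{prop}[subsubsection]{\bf Proposition}
\newtheorem{innercustomthm}{Theorem}
\newenvironment{customthm}[1]
  {\renewcommand\theinnercustomthm{#1}\innercustomthm}
  {\endinnercustomthm}
\theoremstyle{definition}
\newtheorem{rmk}[subsubsection]{\it Remark}

\title{A non-abelian analogue of a theorem of Rohrlich}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $p$ be a prime and $N$ a positive integer prime to $p$. We prove that for every sufficiently large even $k$, all but finitely many non-CM newforms $f$ of weight $k$, trivial character, and level $Np^n$ ($n\geq 0$) satisfy
$$
\eps(f)=+1\implies L(f,k/2)\neq 0.
$$
In particular, the rank part of the Bloch--Kato conjecture holds for all but finitely many of those with root number $+1$. This follows from an unlikely intersection theorem for Galois-stable sets of newforms lying on curves in the spectrum of the $p$-adic Hecke algebra. The $p$-adic local Langlands correspondence and an induction on the level place the forms with vanishing central value on such curves, and transcendence theory shows that the curves contain few of them.
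\end{abstract}
\maketitle

\section{Introduction}

Let $f$ be a newform of even weight $k$; all newforms in this paper have trivial character. Let $\Q(f)$ be its Hecke field and $\eps(f)$ its root number. For a prime $\lambda$ of $\Q(f)$, let $V_{f,\lambda}$ be the self-dual twist of the $\lambda$-adic Galois representation of $f$. The conjecture of Bloch and Kato predicts that
$$
\dim H^1_f(\Q,V_{f,\lambda})\stackrel{?}{=}\ord_{s=k/2}L(f,s).
$$
Kato \cite[Thm.~14.2]{Ka} proved that the left side is zero when the right side is.

Converse theorems, such as those of Skinner and Urban \cite{SU} and Skinner \cite{Sk}, pass from the left side to the right. For elliptic curves, the converse in ranks $0$ and $1$ has now been announced at every prime \cite{OA} (see also \cite{BT}). A main use of these theorems is to verify the conjecture in families, as in \cite[Thm.~D]{Sk}. The information on Selmer groups that goes into such an application is statistical, and so is the conclusion. A much stronger conclusion is known for the twists of a fixed form by characters of $p$-power conductor: by Rohrlich's theorem \cite{Ro}, only finitely many central values vanish. In this paper we prove a finiteness theorem of this kind for the family of \emph{all} newforms whose level is a fixed integer times a power of $p$.

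\begin{customthm}{A}\label{thmA}
Let $p$ be a prime and $N$ a positive integer prime to $p$. There is an integer $k(N,p)$ such that for each even $k\geq k(N,p)$ the implication
$$
\eps(f)=+1\implies L(f,k/2)\neq 0
$$
holds for all but finitely many non-CM newforms $f$ of weight $k$ and level $Np^n$, $n\geq 0$.
\end{customthm}

\noindent There is no hypothesis on $p$, on the local components of $f$, or on its residual representations. A quadratic twist only changes $N$, so the theorem also gives simultaneous non-vanishing for any finite set of quadratic twists with root number $+1$. Together with Kato's theorem it gives:

\begin{customthm}{A$'$}
Let $k\geq k(N,p)$ be even and let $n$ be sufficiently large in terms of $N$, $p$, and $k$. Then every non-CM newform $f$ of weight $k$, level $Np^n$, and root number $+1$ satisfies
$$
\dim H^1_f(\Q,V_{f,\lambda})=\ord_{s=k/2}L(f,s)=0\quad\text{for every $\lambda$.}
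$$
\end{customthm}

For comparison, mollified moments give non-vanishing for about half of the forms with root number $+1$; see Iwaniec and Sarnak \cite{IS} and, for prime power level, Balkanova and Frolenkov \cite{BF}. Greenberg \cite{Gr} conjectured a finiteness statement within a single Hida family, whereas most of the forms in Theorem \ref{thmA} lie in no Hida family. Our bound $k(N,p)$ is not effective. In particular, we do not prove the statement in weight two, where it would concern the Birch--Swinnerton-Dyer conjecture. Section \ref{weighttwo} explains what is missing.

Theorem \ref{thmA} is deduced from a result in which $L$-functions do not appear. Let $\CF=\CF(N,p)$ be the set of newforms of all even weights and all levels $Np^n$. Each $f\in\CF$ gives a subrepresentation of the $p$-adically completed cohomology of tame level $N$. We call $\Sigma\subset\CF$ \emph{thin} if the closure of the sum of these subrepresentations, for $f\in\Sigma$, is dual to a torsion module over the Iwasawa algebra of $\PGL_2(\Zp)$. We show that a thin set lies on finitely many curves in the spectrum of the $p$-adic Hecke algebra.

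\begin{customthm}{B}\label{thmB}
Let $\Sigma\subset\CF$. Suppose
\begin{itemize}
\item[(a)] $\Sigma$ is thin;
\item[(b)] $\Sigma$ is stable under $\Gal(\bQ/\Q)$.
\end{itemize}
Then for all but finitely many $k$, the set $\Sigma$ contains only finitely many non-CM forms of weight $k$.
\end{customthm}

To deduce Theorem \ref{thmA}, which is done in Section \ref{BimpliesA}, we must show that the forms with $\eps(f)=+1$ and $L(f,k/2)=0$ form a thin set. Following Colmez and Wang \cite{CW}, we turn the modular symbol $\{0,\infty\}$ into a local Galois cohomology class. The sign decomposition of local cohomology, found by Burungale, Kobayashi, Nakamura, and Ota \cite{BKNO}, then shows that the vanishing of the central value is a constructible condition on the Hecke algebra. So if the set is not thin, the central value vanishes for a positive proportion of the forms of level $N$ and growing weight. This last statement does not mention $p$. We may therefore change the prime and remove the prime factors of $N$ one at a time, as Khare and Wintenberger \cite{KW} do for Serre's conjecture. The induction ends at $N=1$ and $p=2$, where completed homology is too small to have two pieces of positive rank.

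The proof of Theorem \ref{thmB} starts from a counting argument, which shows that in each weight the Hecke fields of the forms in $\Sigma$ have bounded degree over $\Q(\mu_{p^\infty})$. On a curve containing infinitely many of them, the Hecke eigenvalues are then algebraic functions of finitely many powers $\xi^s$, $s\in\Qp$, of one coordinate $\xi$. The principle that small Hecke fields force complex multiplication is due to Hida \cite{Hi}. The use of short sums of roots of unity, together with rigidity of power series, to produce such expressions is due to Stubley \cite{St}. Both treat ordinary families, where the weight supplies the coordinate and the $U_p$-eigenvalue is an analytic function. We have neither. We obtain the coordinate from Ax's theorem, and we compare the expressions coming from different weights. This attaches a Weil $\ell$-number to each exponent $s$ occurring in the $\ell$th eigenvalue, and so bounds the number of exponents independently of $\ell$. By Chebotarev's theorem the bound passes to an open subset of the Galois group, which is impossible without complex multiplication.

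\section{The proof of Theorem \ref{thmB}}

We fix embeddings $\bQ\subset\C$ and $\bQ\subset\bQp$, and we put $\Q_\infty=\Q(\mu_{p^\infty})$. The letter $\ell$ denotes a prime not dividing $Np$, and $\O$ denotes the ring of integers of a finite extension of $\Qp$, enlarged as needed. Scalars are extended without comment when we take eigenspaces.

\subsection{Modular symbols and completed cohomology}\label{symbols}
Let $G=\PGL_2(\Qp)$ and $K=\PGL_2(\Zp)$, and let $K_m$ be the image of $1+p^mM_2(\Zp)$. Put $\Lambda=\Zp[\![K]\!]$ and $\Lambda_2=\Zp[\![K_2]\!]$. The group $K_2$ is uniform, so $\Lambda_2$ is a noetherian domain. A finitely generated $\Lambda$-module $Q$ is called torsion if it is torsion over $\Lambda_2$. We write $Q^*=\Hom_{cts}(Q,\Qp)$.

Let $\Gamma\subset\PGL_2(\Q)$ be the image of the group of matrices in $\GL_2(\Z[1/p])$ with lower left entry in $N\Z[1/p]$. Let $\Delta$ be the group of degree zero divisors on $\mathbb P^1(\Q)$, and let
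$$
\CH=\Hom_\Gamma(\Delta,C(G,\Qp)).
$$
Thus $\Phi\in\CH$ satisfies $\Phi(\gamma D)(\gamma g)=\Phi(D)(g)$, and $G$ acts by right translation. As $G=\Gamma K$, the space $\CH$ is dual to the finitely generated module $\Lambda\otimes_{\Z[\Gamma\cap K]}\Delta$. It is an admissible unitary Banach representation of $G$, namely the plus part of compactly supported completed cohomology with trivial central character. The Hecke operators $T_\ell$ act on it and commute with $G$.

Let $W_k=\mathrm{Sym}^{k-2}\otimes\det^{1-k/2}$. By Frobenius reciprocity, $\Hom_{K_m}(W_k,\CH)$ is a space of classical modular symbols of weight $k$. By the Eichler--Shimura isomorphism, the locally algebraic vectors of $\CH$ are the sum of an Eisenstein part, a part that is old at $N$, and one subrepresentation
$$
\CH_f\cong\pi_{f,p}\otimes W_k
$$
for each $f\in\CF$. Here $k$ is the weight of $f$ and $\pi_{f,p}$ is its local component at $p$. The operator $T_\ell$ acts on $\CH_f$ by
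$$
t_\ell(f)=\ell^{1-k/2}a_\ell(f).
$$

For $\Sigma\subset\CF$, let $\CH(\Sigma)$ be the smallest closed subspace of $\CH$ that contains the $\CH_f$, $f\in\Sigma$, after extension of scalars. Let $M(\Sigma)$ be the $\Lambda$-module dual to its unit ball. By definition, $\Sigma$ is thin if $M(\Sigma)$ is torsion. Since $M(\Sigma\cup\Sigma')$ embeds in $M(\Sigma)\oplus M(\Sigma')$, a finite union of thin sets is thin.

Let $t_\ell$ be the endomorphism of $M(\Sigma)$ given by $T_\ell$, and let $\T(\Sigma)$ be the closed $\Zp$-algebra generated by the $t_\ell$. Each $f\in\Sigma$ defines a homomorphism $x_f:\T(\Sigma)\rightarrow\bZp$, and these are jointly injective. We write $b(f)$ for $x_f(b)$. The $p$-adic representations $\rho_f$, twisted to have cyclotomic determinant, give a continuous pseudocharacter $\tau:G_\Q\rightarrow\T(\Sigma)$ with $\tau(\mathrm{Frob}_\ell)=t_\ell$. Put $M=M(\CF)$ and $\T=\T(\CF)$.

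Let $\cV$ be Colmez's functor \cite{Co}, normalized as in \cite{PT} to be an exact covariant functor from compact $G$-modules to representations of $G_\Qp$. It kills finite modules, and $\cV(Q)[1/p]\neq0$ if $Q^*$ is infinite-dimensional.

\begin{prop}[\cite{Pan}, \cite{PT}]\label{LL}
The ring $\T$ is noetherian, and $\cV(M)$ is a finitely generated $\T$-module. If $\rho_f|_{G_\Qp}$ is irreducible, then the $x_f$-eigenspace of $\CH(\CF)$ is the absolutely irreducible Banach representation $\Pi_f$ attached to $\rho_f|_{G_\Qp}$ by the $p$-adic local Langlands correspondence.
\end{prop}

We explain how this follows from the references. By \cite[Thms.~1.3, 1.4]{PT}, a finite product $Z$ of local pseudodeformation rings acts on $M$ through the center of the category, and $\End_G(M)$ and $\cV(M)$ are finite over $Z$. By local-global compatibility (\cite[\S6.3]{Pan}, with the restrictions on $p$ removed in \cite[\S7]{PT}), $Z$ acts on $\CH_f$ through the trace of $\rho_f|_{G_\Qp}$. Hence it acts on $M$ through $\T$, which gives the first two assertions. By the same results, the eigenspace is a finite sum of copies of $\Pi_f$. Each copy contains a copy of $\CH_f$, so there is only one.

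\subsection{Thin sets}
The first lemma is a variant of a bound of Harris \cite{Ha}.

\begin{lem}\label{count}
Let $Q$ be a finitely generated torsion $\Lambda$-module. There is a constant $C$ such that for all integers $m,X\geq2$,
$$
\sum_{k\leq X}(k-1)\dim\Hom_{K_m}(W_k,Q^*)\leq C(Xp^m)^2.
$$
In particular, for fixed $m$ we have $\sum_{k\leq X}\dim\Hom_{K_m}(W_k,Q^*)=O(X)$.
\end{lem}

\begin{proof}
We may replace $Q$ by $\Lambda_2/\Lambda_2c$ with $c\notin p\Lambda_2$. Then $Q^*$ is the space of functions on $K_2$ killed by $c$. The left side is at most the dimension of the space $P$ of such functions that are, on each coset of $K_m$, sums of matrix coefficients of the $W_k$ with $k\leq X$.

Write the elements of $K_2$ as $\mat1xy{z+xy}$. The cosets of $K_m$ are the congruence classes of $(x,y,z)$ modulo $p^m$. The matrix coefficients in question are $z^{-X}$ times polynomials of degree at most $3X$, and $z\equiv1$ modulo $p$. Let $p^j$ be the least power of $p$ exceeding $3X$, and let $n=m+j$. By Mahler's expansion and Lucas's congruence, a $\Zp$-valued member of $P$ is constant modulo $p$ on the cosets of $K_n$. So $\dim P$ is at most the dimension of the quotient of $\F_p[K_2/K_n]$ by the left ideal generated by $c$. The augmentation ideal of this algebra has nilpotency index at most $3p^n$. The graded ring of $\F_p[\![K_2]\!]$ is a polynomial ring in three variables, in which $c$ has a non-zero symbol. The dimension is therefore $O(p^{2n})$. The last assertion follows by dyadic summation.
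\end{proof}

\begin{lem}\label{curves}
If $\Sigma$ is thin, then $\T(\Sigma)$ has Krull dimension at most $2$.
\end{lem}

\begin{proof}
For a finitely generated $\Lambda_2$-module $Q$, let $\delta(Q)$ be the dimension of the support of its graded module. Then $\delta(Q)\leq3$ if $Q$ is torsion, and $\delta(Q)\geq1$ if $Q$ is infinite. By additivity of multiplicities, passing to the cokernel of an injective endomorphism lowers $\delta$.

We claim that if $Q$ is a $\T[G]$-quotient of $M$ and $\cV(Q)$ has support of dimension $e\geq0$ in $\mathrm{Spec}\,\T$, then $\delta(Q)\geq e+1$. For $e=0$ this holds because $Q$ is infinite. For $e>0$, take a prime $\grq$ in the support with $\dim\T/\grq=e$. Let $Q_1$ be the quotient of $Q/\grq Q$ by its $\T/\grq$-torsion. This torsion is finitely generated over $\Lambda$, so it is killed by one non-zero element. Hence $\cV(Q_1)$ has support $\mathrm{Spec}\,\T/\grq$. A non-zero non-unit $t\in\T/\grq$ is injective on $Q_1$, and $\cV(Q_1/tQ_1)$ has support of dimension $e-1$. The claim follows by induction.

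Every $x_f$, $f\in\Sigma$, is in the support of $\cV(M(\Sigma))$, as $\CH_f$ is infinite-dimensional. So this support is $\mathrm{Spec}\,\T(\Sigma)$, and the lemma follows.
\end{proof}

For the rest of this section, $\Sigma$ satisfies hypotheses (a) and (b) of Theorem \ref{thmB}.

\begin{lem}\label{degree}
For each $k$, the degree $[\Q(f)\Q_\infty:\Q_\infty]$ is bounded as $f$ runs over the members of $\Sigma$ of weight $k$.
\end{lem}

\begin{proof}
Let $f$ have level $Np^n$ with $n$ large, and put $m=\lceil n/2\rceil$. If $\chi$ has conductor dividing $p^m$, then $\pi_{f,p}\otimes\chi$ has conductor dividing $p^{2m}$. A diagonal translate of its new vector is a $K_m$-fixed vector of $\pi_{f,p}$ on which $\diag(\Z_p^\times,1)$ acts by $\chi^{-1}$. So $\dim\pi_{f,p}^{K_m}\geq p^{m-1}$. The same holds for the conjugates of $f$, which lie in $\Sigma$. Lemma \ref{count} now gives $[\Q(f):\Q]\ll p^m$.

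Only finitely many special or exceptional supercuspidal representations have trivial central character. So for large $n$ the parameter of $\pi_{f,p}$ is either $\vartheta\oplus\vartheta^{-1}$, or is induced from a character $\vartheta$ of one of the finitely many quadratic extensions $E/\Qp$, with $\vartheta$ trivial on norms. The groups $\Z_p^\times$ and $E^\times/\Q_p^\times$ are one-dimensional, so the conductor formula shows that the restriction of $\vartheta$ to the units has order divisible by some $p^j\gg p^{n/2}$. The traces $\vartheta(u)+\vartheta(u)^{-1}$ of inertia lie in $\Q(f)$. Thus $[\Q(f)\cap\Q_\infty:\Q]\gg p^m$, which proves the lemma.
\end{proof}

\begin{lem}\label{boundary}
Let $u$ be an element of the Jacobson radical of $\T(\Sigma)$ such that $\T(\Sigma)$ is finite over $\Zp[\![u]\!]$. For each $k$ and each rational $c>0$, only finitely many $f\in\Sigma$ of weight $k$ have $\ord_p u(f)\geq c$.
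\end{lem}

\begin{proof}
The condition $\ord_pu\geq c$ defines an affinoid of dimension at most one. Suppose it contains infinitely many such $f$. After passing to a finite cover and then to one member of a finite affinoid covering, we obtain a free family of Galois representations over a smooth connected affinoid curve, with infinitely many of these $\rho_f$ among its members. It is thus de Rham at $p$, with fixed Hodge--Tate weights, at a Zariski-dense set of points. By Berger and Colmez \cite[Thms.~B, C]{BC}, all members of such a family become semistable over one finite extension of $\Qp$. By Saito's theorem \cite{Sa} the levels of these $f$ are then bounded, which is absurd.
\end{proof}

\subsection{Divisibility of Hecke eigenvalues}
We will need to know that the denominators of the $t_\ell(f)$ detect the weight. The proof uses an auxiliary function that is small at the prime $2$, in the manner of the Borel--Dwork method.

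\begin{prop}\label{divisible}
Let $f$ be a newform of weight $k\geq4$. There are infinitely many primes $\ell$ such that $a_\ell(f)/\ell$ is not an algebraic integer.
\end{prop}

Let $\theta=q\,d/dq$. We use two results of Nesterenko \cite[Lem.~4.1, Thm.~3]{Ne}. The only $\theta$-stable height one prime of $\C[E_2,E_4,E_6]$ is generated by $E_4^3-E_6^2$. A non-zero element of this ring of degree at most $D$ vanishes at $q=0$ to order $O(D^3)$.

\begin{proof}
Suppose not. By the Hecke relations there is an even integer $S$ such that $n\mid a_n(f)$ whenever $(n,S)=1$. Put
$$
h=\sum_{(n,S)=1}a_n(f)q^n,\qquad g=\sum_{(n,S)=1}\frac{a_n(f)}{n}q^n.
$$
Then $h$ is a non-zero cusp form on some $\Gamma_0(S')$, the series $g$ has integral coefficients, and $\theta g=h$. Let $\CQ$ be the graded ring of quasimodular forms of even weight on $\Gamma_0(S')$, and let $F$ be its fraction field. The ring $\CQ$ is normal, $\theta$-stable, and finite over $\C[E_2,E_4,E_6]$.

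We first show that $g\notin F$. Suppose $g\in F$. Since $\theta g\in\CQ$, a height one prime at which $g$ has a pole is $\theta$-stable. So $g\in\CQ[(E_4^3-E_6^2)^{-1}]$. Let $g_0$ be its component of weight $k-2$; then $\theta g_0=h$. If an element of weight $w$ has degree $j$ in $E_2$, with leading coefficient $h_0$, then the coefficient of $E_2^{j+1}$ in its derivative is $(w-j)h_0/12$. Hence $g_0$ has degree $k-2$, and its leading coefficient $h_0$ is a weakly holomorphic form of weight $2-k$. For a suitable constant $c$, the element $g_0-c\,\theta^{k-2}h_0$ has smaller degree. Its derivative is modular by Bol's identity, so it is zero. Thus $h=c\,\theta^{k-1}h_0$. Then $h_0$ has no pole at any cusp, and as its weight is negative it vanishes. This is a contradiction. It follows that $g$ is transcendental over $F$, for otherwise its normalized trace would be a primitive of $h$ in $F$.

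Next, let $H$ be a non-zero polynomial of degree at most $D$ in each of $E_2,E_4,E_6,g$. We claim that
\begin{equation}\label{zero}
\ord_{q=0}H=O(D^6).
\end{equation}
Let $J$ be the degree of $H$ in $g$. Since $g\notin F$, the derivative of a monic polynomial of degree $j\geq 1$ in $F[g]$ has degree exactly $j-1$. So the derivatives of $H$ span the polynomials of degree at most $J$ over $F$, and $H,\theta H,\dots,\theta^JH$ is a basis. Write $\theta^iH=\sum_jP_{ij}g^j$ with $P_{ij}\in\CQ$. Then $\det(P_{ij})$ is a non-zero sum of forms of weight $O(D^2)$. By Cramer's rule its order at $q=0$ is at least that of $H$. It divides its norm to $\C[E_2,E_4,E_6]$, so \eqref{zero} follows from Nesterenko's bound.

Finally, let $D$ be large and $i=\lfloor D^{5/4}\rfloor$. Only odd powers of $q$ occur in $h$, so $2$-adically
$$
g=\sum_{j\geq0}2^j\Bigl(\frac{1-\theta}{2}\Bigr)^jh,
$$
and the coefficient of $2^j$ is an integral series that is a sum of quasimodular forms of weight at most $k+2j$. Consider the $2^{iD^4}$ polynomials of degree less than $D$ in each of $E_2,E_4,E_6,g$ with integer coefficients in $[0,2^i)$. Each is congruent modulo $2^{2i}$ to an integral series over $\Q(f)$ that is a sum of quasimodular forms of weight $O(i)$. Such series form a free $\Z$-module of rank $O(i^3)$, so there are $2^{O(i^4)}$ possible residues. As $i^3=o(D^4)$, two of the polynomials have the same residue. Their difference $H$ is non-zero and divisible by $2^{2i}$. Every conjugate of its $n$th coefficient has absolute value at most $2^i(n+2)^{O(D)}$. So $\ord_{q=0}H\geq\exp(cD^{1/4})$ for some $c>0$, contradicting \eqref{zero}.
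\end{proof}

\subsection{Sums of roots of unity}\label{sums}
Suppose that Theorem \ref{thmB} is false. Then some quotient $R$ of $\T(\Sigma)$ by a minimal prime has the following property for infinitely many $k$:
\begin{equation}
\text{$x_f$ factors through $R$ for infinitely many non-CM $f\in\Sigma$ of weight $k$.}\tag{rich}
\end{equation}
We call such $k$ rich. By Lemma \ref{curves}, $R$ is a complete local domain of dimension $2$, so a non-zero element of $R$ vanishes at only finitely many $x_f$. Let $R^+\supset\bZp$ be the integral closure of $R$ in an algebraic closure of its fraction field. For rich $k$, replacing forms by $\Gal(\bQp/\Qp)$-conjugates gives an infinite set $\Sigma_k$ of forms as in (rich) for which $x_f$ extends to a $\bZp$-algebra map $R^+\rightarrow\bZp$. We fix these extensions.

In this subsection and the next we fix a rich $k$, and constants may depend on it. To avoid repeated passage to subsequences, choose a non-principal ultrafilter on $\Sigma_k$. Let $\Omega$ be the corresponding ultrapower of $\bQp$. Evaluation embeds $R^+$ in $\Omega$. Let $\Xi\subset\Omega^\times$ be the ultrapower of $\mu_{p^\infty}$. It is a divisible $\Zp$-module with torsion subgroup $\mu_{p^\infty}$. Put $b_\ell=\ell^{k/2-1}t_\ell$, so that $b_\ell(f)=a_\ell(f)$ for $f$ of weight $k$. By Lemma \ref{degree} we may assume that $d=[\Q(f)\Q_\infty:\Q_\infty]$ is constant on $\Sigma_k$.

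\begin{lem}\label{roots}\hfill
\begin{itemize}
\item[(i)] Elements of $\Xi$ that are distinct modulo $\mu_{p^\infty}$ are linearly independent over $\Q_\infty$. So the subring $\Z[\Xi]\subset\Omega$ is the group ring of $\Xi/\mu_{p^\infty}$ over $\Z[\mu_{p^\infty}]$, and it is normal.
\item[(ii)] Let $b$ be an integer polynomial in the $b_\ell$. The polynomials $\prod_\sigma(U-b(f^\sigma))$, where $f^\sigma$ runs over the $d$ conjugates of $f$ over $\Q_\infty$, define a monic $P_b\in\Z[\Xi][U]$ with $P_b(b)=0$. For $b=b_\ell$, each coefficient of $P_b$ is a sum of $\ell^{O(1)}$ elements of $\pm\Xi$.
\item[(iii)] If $\xi_1,\dots,\xi_r\in\Xi$ are independent over $\Zp$, then evaluation embeds the power series ring $\O[\![\xi_1-1,\dots,\xi_r-1]\!]$ in $\Omega$.
\end{itemize}
\end{lem}

\begin{proof}
For $a\geq1$, roots of unity of $p$-power order in distinct cosets of $\mu_{p^a}$ are linearly independent over $\Q(\mu_{p^a})$. This gives (i).

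Write $\alpha\in\Z[\mu_{p^\infty}]$ as $\sum\alpha_j\zeta_j$, with $\alpha_j\in\Z[\mu_p]$ and the $\zeta_j$ in distinct cosets of $\mu_p$. The mean of $|\alpha|^2$ over the conjugates is the sum of the means of the $|\alpha_j|^2$. So if all conjugates of $\alpha$ are bounded by $Y$, then $\alpha$ is a sum of $O(Y^2)$ elements of $\pm\mu_{p^\infty}$. With Deligne's bound this gives (ii).

By Monsky's theorem \cite[\S2]{Mo}, the zeros in $\mu_{p^\infty}^r$ of a non-zero power series over $\O$ lie in finitely many sets of the form $\prod\zeta_i^{e_i}=\zeta$, with $0\neq(e_i)\in\Z_p^r$. This gives (iii).
\end{proof}

\begin{lem}\label{trdeg}
The $t_\ell$ generate a subfield of $\Frac\,R$ of infinite transcendence degree over $\Qp$.
\end{lem}

\begin{proof}
The $t_\ell(f)$ are algebraic numbers, so a polynomial relation over $\bQp$ splits into relations over $\bQ$. It is therefore enough to treat the transcendence degree over $\Q$.

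Suppose all $b_\ell$ are algebraic over $\Q(b_{\ell_1},\dots,b_{\ell_r})$. By Lemma \ref{roots}(ii) they are then algebraic over $\Q(A)$ for one finitely generated group $A\subset\Xi$. The coefficients of the minimal polynomial of $b_\ell$ over $\Q(\Xi)$ lie in $\Z[\Xi]$ and are algebraic over $\Q(A)$. By Lemma \ref{roots}(i), they only involve elements of $\Xi$ with a power in $A$. So every $b_\ell$ is integral over $\Z[A]$.

Let $F$ be the algebraic closure of $\Q(b_{\ell_1},\dots,b_{\ell_r})$ in $F'=\Q(A,b_{\ell_1},\dots,b_{\ell_r})$. By generic freeness there is a finitely generated ring $B$ with fraction field $F$ such that $B[A]$ is free over $B$. The fields $F(b_\ell)$ and $F'$ are linearly disjoint over $F$, so $B[b_\ell]\otimes_BB[A]=B[A,b_\ell]$, which is finite over $B[A]$. By faithful flatness every $b_\ell$ is integral over $B$.

Now $B\subset R^+[1/t]$ for some non-zero $t\in R$. Choose a rich $k'>k$ and $f'\in\Sigma_{k'}$ with $t(f')\neq0$. The algebraic numbers $b_\ell(f')=\ell^{(k-k')/2}a_\ell(f')$ are integral over the finitely generated ring $x_{f'}(B)$. Applying a $\bQ$-algebra map $\bQ[x_{f'}(B)]\rightarrow\bQ$ shows that they are integral outside a fixed finite set of primes. So $\ell\mid a_\ell(f')$ for all large $\ell$, contradicting Proposition \ref{divisible}.
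\end{proof}

\subsection{A coordinate on the curve}\label{coordinate}
We recall Ax's theorem \cite[Thm.~3]{Ax}. Let $\CD$ be a set of derivations of a field of characteristic zero, with common field of constants $C$. Let $y_j,z_j$ ($1\leq j\leq n$) satisfy $\partial y_j=\partial z_j/z_j$ for $\partial\in\CD$, and suppose the $y_j$ are $\Q$-linearly independent modulo $C$. Then
\begin{equation}\label{Ax}
\mathrm{trdeg}_C\,C(y_1,z_1,\dots,y_n,z_n)\geq n+\mathrm{rank}(\partial y_j)_{\partial,j}.
\end{equation}

\begin{prop}\label{xi}
There is an element $\xi\in R^+\cap\Xi$ of infinite order such that the ring generated by $R$ and $\O[\![\xi-1]\!]$ is finite over each of them.
\end{prop}

\begin{proof}
The integer polynomials in the $b_\ell$ are dense in $\T(\Sigma)$, and $\T(\Sigma)/p$ has dimension at most one. So we can choose such a polynomial $u$ as in Lemma \ref{boundary}. By Lemma \ref{trdeg}, choose $b,b'$ among the $b_\ell$ that are algebraically independent over $\Qp$. By Lemma \ref{roots}(ii) there are $\Zp$-independent $\xi_1,\dots,\xi_r\in\Xi$ and a finitely generated subgroup $A$ of $\prod\xi_i^{\Zp}$, containing the $\xi_i$, such that the coefficients of $P_u$, $P_b$, and $P_{b'}$ lie in $\O[A]$.

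Let $B=\O[\![\xi_1-1,\dots,\xi_r-1]\!]\subset\Omega$ and $B'=B[u,b,b']$. The ring $B'$ is a complete local domain, finite and finitely presented over $B$. So its inclusion in $\Omega$ is given by continuous homomorphisms $B'\rightarrow\bZp$, indexed by a set in the ultrafilter. It follows that $u$ is not a unit in $B'$ and that $B'$ contains the subring $\Zp[\![u]\!]$ of $R$.

Put $y_i=\log\xi_i$, and embed $B'$ in an algebraic closure $F$ of $\Frac\,\bQp[\![y_1,\dots,y_r]\!]$. Let $\CD$ be the space of $F$-linear combinations of the $\partial_i=\partial/\partial y_i$ that kill $u$. It has dimension $r-1$. By the chain rule its field of constants $C$ contains $\Zp[\![u]\!]$. Hence $C$ contains $b$ and $b'$, which are integral over that ring.

Let $z_1,\dots,z_n$ be a basis of $A$. As $b,b'\in C$ are algebraic over $\bQp(z_1,\dots,z_n)$, the $z_j$ have transcendence degree at most $n-2$ over $C$. The $\log z_j$ are linear forms in the $y_i$ and span all such forms. So the $z_j$ and $\log z_j$ together have transcendence degree at most $n+r-2$, while the right side of \eqref{Ax} is $n+r-1$. Therefore $\CD$ kills $\log z$ for some $1\neq z\in A$. After a change of $\Zp$-basis we may assume that $z$ is a power of $\xi=\xi_1$. Then $\CD$ is spanned by $\partial_2,\dots,\partial_r$. These derivations kill $u$, and so they kill the coefficients of its minimal polynomial over $B$. Those coefficients therefore lie in $\O[\![\xi-1]\!]$.

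It follows that $\Zp[\![u]\!]\subset\O[\![\xi-1]\!][u]$, so the ring $R'$ generated by $R$ and $\O[\![\xi-1]\!]$ is finite over $\O[\![\xi-1]\!]$. The constant term $c$ of the minimal polynomial of $u$ divides that of $P_u$ in $B$. By Lemma \ref{boundary}, applied to all the conjugates $f^\sigma$, the valuation of the latter at $f$ tends to zero. So $c$ is non-zero modulo the maximal ideal of $\O$. As $c\in uR'$, the ring $R'/(p,u)$ is finite. Thus $R'$ is finite over $R$, and $\xi\in R^+$.
\end{proof}

Choose compatible $p$-power roots of $\xi$. This defines $\xi^s\in R^+\cap\Xi$ for $s\in\Qp$, and these elements are linearly independent over $\bQp$.

\begin{prop}\label{minpoly}
Each $t_\ell$ is algebraic over $\bQp(\xi^s:s\in\Qp)$, with minimal polynomial
$$
m_\ell(U)=\sum_{i=0}^{e}\ \sum_{s\in\Qp}c_{\ell,i,s}\,\xi^s\,U^{e-i}\qquad(e=e_\ell\leq d),
$$
where the sums are finite and
\begin{itemize}
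\item[(i)] the $c_{\ell,i,s}$ lie in a finite extension $L$ of $\Q_\infty$ that does not depend on $\ell$;
\item[(ii)] $\ell^{i(k/2-1)}c_{\ell,i,s}$ is an algebraic integer whose conjugates have size $\ell^{O(1)}$;
\item[(iii)] every complex conjugation in $\Gal(\bQ/\Q)$ takes $c_{\ell,i,s}$ to $c_{\ell,i,-s}$.
\end{itemize}
\end{prop}

\begin{proof}
Let $b$ be an integer polynomial in the $b_\ell$. Choose independent $\xi_1,\dots,\xi_r$, with $\xi_1$ one of the chosen roots of $\xi$, so that $P_b$ only involves elements of $\mu_{p^\infty}\prod\xi_i^\Zp$. Let $B$ be the corresponding power series ring. Setting $\xi_2=\dots=\xi_r=1$ is a retraction $B\rightarrow\O[\![\xi_1-1]\!]$. So the minimal polynomial of $b$ over $\O[\![\xi_1-1]\!]$ stays irreducible over $B$, and hence divides $P_b$. Applying the retraction, we find that $b$ is a root of a monic polynomial $P_b^0$ of degree $d$ over $\Z[\mu_{p^\infty}][\xi^s:s\in\Qp]$.

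By the primitive element theorem, the $t_\ell$ together generate an extension of $\Q_\infty(\xi^s:s\in\Qp)$ of degree at most $d$. Its Galois closure meets $\bQp(\xi^s:s\in\Qp)$ in $L(\xi^s:s\in\Qp)$, for some finite $L/\Q_\infty$, and this field contains the coefficients of every $m_\ell$. The minimal polynomial of $b_\ell$ divides $P^0_{b_\ell}$, so by normality its coefficients lie in $\overline\Z[\xi^s:s\in\Qp]$. This gives (i) and the integrality in (ii). Under any complex embedding of $\bQ$ and any unitary character of the group of monomials $\xi^s$, the roots of $P^0_{b_\ell}$ have size $\ell^{O(1)}$ by Lemma \ref{roots}(ii). So do the coefficients of its monic factors. Averaging over the characters gives the bound in (ii).

For (iii), evaluate $m_\ell(t_\ell)=0$ at the $f\in\Sigma_k$ for which $\xi(f)$ is a root of unity, and apply a complex conjugation. It fixes the totally real number $t_\ell(f)$ and inverts each $\xi^s(f)$. We obtain a monic equation for $t_\ell$ of the same degree, which must be $m_\ell$.
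\end{proof}

\subsection{Comparing different weights}
Let $k_0<k_1<\cdots$ be the rich weights. We write $\xi_j$, $L_j$, and $c^{(j)}_{\ell,i,s}$ for the objects attached to $k_j$. The field $\Frac\,R^+$ has a derivation $\partial$ extending $d/du$, with constants $\bQp$. By the chain rule, $\partial\xi_j^s/\xi_j^s=s\,\partial\xi_j/\xi_j$. When applying \eqref{Ax} to $\partial$, we adjoin the necessary logarithms without enlarging the constants.

\begin{lem}\label{compare}
After replacing each $\xi_j$ by a power $\xi_j^a$ with $a\in\Q_p^\times$, the quotient $\eta_j(s)=\xi_0^s/\xi_j^s$ is constant for all $s\in\Qp$. Thus $\log\eta_j(s)=sy_j$ for some $y_j\in\bQp$, and
$$
c^{(j)}_{\ell,i,s}=c^{(0)}_{\ell,i,s}\,\eta_j(s).
$$
\end{lem}

\begin{proof}
Two algebraically independent $t_\ell$ are algebraic over the field generated by $n$ powers of $\xi_0$ with $\Q$-independent exponents. They are also algebraic over the field generated by $n'$ such powers of $\xi_j$. These $n+n'$ elements and their logarithms have transcendence degree at most $(n+n'-2)+2$ over $\bQp$. By \eqref{Ax} the logarithms are $\Q$-dependent modulo constants. So $\partial\xi_0/\xi_0=a\,\partial\xi_j/\xi_j$ with $a\in\Q_p^\times$, which gives the first assertion. Evaluating at any point gives the formula for $\log\eta_j(s)$. The polynomial $m_\ell$ is now independent of $j$, and this gives the last formula.
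\end{proof}

Let $A_\ell$ be the finite set of exponents $s$ that occur in $m_\ell$. By Proposition \ref{minpoly}, $A_\ell=-A_\ell$. For $s\in A_\ell$, the number $\eta_j(s)$ lies in $L_0L_j$, and all its complex absolute values are $1$.

\begin{prop}\label{bounded}
The cardinality of $A_\ell$ is bounded as $\ell$ runs over the primes that topologically generate a subgroup of index at most $2$ in $\Z_p^\times$.
\end{prop}

\begin{proof}
We normalize a valuation $v$ of $\bQ$ above $\ell$ by $v(\ell)=1$. Choose $f\in\Sigma_{k_1}$ such that $\xi_1(f)$ is a root of unity. Suppose that, for some $\ell$, all the numbers $\ell^{i(k_0/2-1)}c^{(1)}_{\ell,i,s}$ are integral. Then so is $\ell^{k_0/2-1}t_\ell(f)$, and hence $\ell\mid a_\ell(f)$. So by Proposition \ref{divisible}, for infinitely many $\ell$ there are $v\mid\ell$, $i$, and $s\in A_\ell$ such that
\begin{equation}\label{ab}
0\leq\alpha<\beta,\qquad\text{where }\ \alpha=v\bigl(\ell^{i(k_0/2-1)}c^{(0)}_{\ell,i,s}\bigr),\quad\beta=-v(\eta_1(s)).
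\end{equation}
In particular $y_1\neq0=y_0$. The same argument applies to any two rich weights, so the $y_j$ are distinct.

By Lemma \ref{trdeg}, the sets $A_\ell$ generate a group of infinite rank, on which every $\eta_j$ takes algebraic values. The $p$-adic six exponentials theorem \cite{Se} says that if $y,y'$ are $\Q$-independent and $s_1,s_2,s_3$ are $\Q$-independent and small, then the six numbers $\exp(s_iy)$, $\exp(s_iy')$ are not all algebraic. So the $y_j$ lie on one $\Q$-line. Pass to a subsequence of the weights along which they are monotone, and renumber. We may then assume that
$$
y_j=n_jy_1,\qquad n_j\in\Q,\qquad 0=n_0<n_1=1<n_2<\cdots.
$$
Thus $v(\eta_j(s))=n_jv(\eta_1(s))$ for all $s\in A_\ell$ and all finite places $v$.

We claim that $n_j\rightarrow\infty$. Take $\ell,v,i,s$ as in \eqref{ab}. Proposition \ref{minpoly}(ii) for the weight $k_2$ gives $\alpha-n_2\beta\geq-i(k_2-k_0)/2$. As $\alpha<\beta$ and $i$ is bounded, we get $0<\beta\leq C$ for an integer $C$ independent of $\ell$. Given $j$, take such an $\ell$ that is unramified in $L_0L_1L_j$. Then $\beta$ and $n_j\beta$ are integers. So $C!\,n_j\in\Z$, which proves the claim.

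Now let $\ell$ be arbitrary and $s\in A_\ell$, and choose $i$ with $c^{(0)}_{\ell,i,s}\neq0$. For a finite place $v\nmid\ell$ we have $v(c^{(0)}_{\ell,i,s})+n_jv(\eta_1(s))\geq0$ for all $j$. So $v(\eta_1(s))\geq0$. The same holds for $-s$, so $\eta_1(s)$ is a unit away from $\ell$. By Kronecker's theorem it is determined, up to a root of unity, by its valuations above $\ell$. As $\log\eta_1(s)=sy_1$, these valuations determine $s$.

Let $D=[L_0L_1:\Q_\infty]$, and let $\ell$ be as in the proposition. There are at most $2D$ places of $L_0L_1$ above $\ell$, and their valuations take values in $\frac1{D!}\Z$. In any sufficiently large number field inside $L_0L_1$, the local degree at each of them is at least $1/(2D)$ times the global degree. By Proposition \ref{minpoly}(ii) and the product formula, the valuations of $c^{(0)}_{\ell,i,s}$ and $c^{(1)}_{\ell,i,s}$ at these places are bounded independently of $\ell$. So are those of their quotient $\eta_1(s)$. This leaves boundedly many possibilities for $s$.
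\end{proof}

\subsection{Finishing the proof of Theorem \ref{thmB}}
Put $\xi=\xi_0$. Let $\CE$ be the algebraic closure of $\bQp(\xi^s:s\in\Qp)$ in $\Frac\,R^+$. By a monomial we mean an element $c\xi^s$ with $c\in\bQ_p^\times$. Let $\rho:G_\Q\rightarrow\GL_2(\Frac\,R^+)$ be the semisimple representation with trace $\tau$. A non-CM $\rho_f$ is irreducible on every open subgroup \cite{Ri}, so the same is true of $\rho$. We will contradict this.

Replace $\xi$ by a $p$-power root and enlarge $\O$, so that the field generated by $R$ over $F=\Frac\,\O[\![\xi-1]\!]$ is linearly disjoint from $F_\infty=F(\bQp,\xi^{1/p^\infty})$. Every automorphism of $F_\infty/F$ then extends so as to fix $t_\ell$, and hence it fixes $m_\ell$. So $m_\ell$ has exponents in $\Zp$ and coefficients in $\O$.

The primes in Proposition \ref{bounded} are those whose Frobenius lies in a certain non-empty open subset $Y\subset G_\Q$. For $g\in Y$, Chebotarev's theorem shows that $\tau(g)$ is a limit of $t_\ell$ for such primes. The corresponding $m_\ell$ have bounded degree and boundedly many terms. As $\O$ and $\Zp$ are compact, a subsequence converges to a monic polynomial of the same shape. Thus $\tau(g)\in\CE$.

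Choose $g\in Y$ with $\tau(g)\neq0$. Choose an open subgroup $H$ such that $gH\subset Y$, such that $\tau$ has no zero on $H$ or $gH$, and such that the eigenvalues of $\rho(H)$ are congruent to $1$ modulo the maximal ideal of $R^+$. The identity
$$
\tau(gh^2)=\tau(h)\tau(gh)-\det\rho(h)\,\tau(g)
$$
shows that $\tau(h)\in\CE$ for all $h\in H$.

Let $\alpha$ be an eigenvalue of some $h\in H$. For $x\in\Zp$, the element $\alpha^x$ is an eigenvalue of an element $h^x$ of the closure of $h^\Z$, so it lies in $\CE$. Take $x\notin\Q$. Then $\alpha$ and $\alpha^x$ are algebraic over the field generated by $n$ powers of $\xi$ with $\Q$-independent exponents. These $n+2$ elements and their logarithms have transcendence degree at most $n+2$. By \eqref{Ax}, $\partial\alpha/\alpha\in\Qp\cdot\partial\xi/\xi$. So every eigenvalue of every element of $H$ is a monomial.

Not all these eigenvalues are constant, for otherwise $\tau$ would be constant, contrary to Lemma \ref{trdeg}. So we can choose $h\in H$ and a basis with $\rho(h)=\diag(\alpha,\alpha')$, where $\alpha=c\xi^s$, $\alpha'=c'\xi^{-s}$, and $s\neq0$. Let $h'\in H$, and let $w,w'$ be the diagonal entries of $\rho(h')$. They can be solved for in terms of $\tau(h')$ and $\tau(hh')$, so they lie in $\bQp(\xi^t:t\in V)$ for a finite-dimensional $\Q$-space $V\subset\Qp$. Choose $x\in\Zp$ with $sx\notin V$. If $\beta,\beta'$ are the eigenvalues of $h^xh'$, then
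$$
w\alpha^x+w'\alpha'^x=\beta+\beta'\neq0.
$$
Grade the monomials by a $\Q$-linear form on $\Qp$ that kills $V$ and takes $sx$ to $1$. The terms on the left have degrees $1$ and $-1$. The terms on the right are non-zero monomials of opposite degrees. So the two sides agree term by term, and multiplying the terms gives $ww'=\det\rho(h')$. Thus every element of $\rho(H)$ is upper or lower triangular. A group is not the union of two proper subgroups, so $\rho|_H$ is reducible. This contradiction proves Theorem \ref{thmB}.

\begin{rmk}
We record where the hypotheses were used.
\begin{itemize}
\item[(i)] Thinness puts $\Sigma$ on finitely many curves (Lemma \ref{curves}). Together with Galois stability it bounds the Hecke fields (Lemma \ref{degree}). Galois stability is used again at the end of the proof of Proposition \ref{xi}.
\item[(ii)] The existence of infinitely many rich weights on one curve is used in Lemma \ref{trdeg} and Proposition \ref{bounded}. This is the source of the finite set of excluded weights.
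\item[(iii)] The exclusion of CM forms is used only in the last subsection. In a CM family, $t_\ell$ is zero or a sum of two monomials, and the $\eta_j(s)$ are values of algebraic Hecke characters.
\end{itemize}
\end{rmk}

\section{Theorem A follows from Theorem B}\label{BimpliesA}

Call a newform $f$ of weight $k$ \emph{exceptional} if $\eps(f)=+1$ and $L(f,k/2)=0$. Let $\CB(N,p)$ be the set of exceptional forms in $\CF(N,p)$. It is Galois stable by Shimura's theorem \cite{Sh}. By Theorem \ref{thmB}, it remains to show that $\CB(N,p)$ is thin.

\subsection{The central value and a local cohomology class}
Let $a=\diag(p,1)$ and $w=\mat0110$. For a unitary Banach representation $\Pi$ of $G$, let $E(\Pi)$ be the space of $\diag(\Z_p^\times,1)$-coinvariants of the space of $a$-invariant continuous functionals on $\Pi$. The element $w$ acts on $E(\Pi)$ as an involution. We use the following results of Colmez \cite[\S V.2, Thm.~I.5.2, Cor.~VI.6.2]{Co}; see \cite{CDP} for the correspondence at all primes, and also \cite[\S3]{Na}.
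\begin{itemize}
\item[(C1)] For $Q$ dual to the unit ball of an admissible unitary Banach representation, there is a functorial map $Q^{a=1}\rightarrow H^1(\Qp,\cV(Q))$. It is the composite of the natural map to the $\psi$-invariants of the $(\varphi,\Gamma)$-module of $\cV(Q)$, Fontaine's identification of these with Iwasawa cohomology, and corestriction.
\item[(C2)] If $\Pi$ corresponds to an absolutely irreducible two-dimensional $V$, then this map identifies $E(\Pi)$ with the two-dimensional space $H^1(\Qp,V)$. If $\langle\ ,\ \rangle$ is the Tate pairing, then $\langle wx,y\rangle$ is alternating.
\end{itemize}
The Tate pairing is symmetric and perfect, so in (C2) the involution $w$ is not a scalar. Its two eigenspaces are therefore lines. This is the local sign decomposition of \cite{BKNO}.

Define a functional on $\CH$ by
$$
\omega(\Phi)=\Phi([\infty]-[0])(1).
$$
It is $a$-invariant, because $a\in\Gamma$ fixes $0$ and $\infty$. Let $z\in H^1(\Qp,\cV(M))$ be its image under (C1). For $f\in\CF$, let $z_f$ be the image of $z$ in the cohomology of $\cV(M)\otimes_{\T,x_f}\bQp$.

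We also need the involution $W$ of $\CH$ given by $(W\Phi)(D)(g)=\Phi(w_ND)(w_Ng)$, where $w_N=\mat0{-1}N0$. It commutes with $G$ and with the $T_\ell$. If $f$ has level $N$ and weight $k$, then $W$ acts on $\CH_f$ by $(-1)^{k/2}\eps(f)$.

\begin{lem}\label{criterion}
Let $f\in\CF$ have weight $k$. Suppose that $\eps(f)=+1$ and that $\rho_f|_{G_\Qp}$ is irreducible. Then $L(f,k/2)=0$ if and only if $z_f=0$.
\end{lem}

\begin{proof}
By Proposition \ref{LL}, the exactness of $\cV$, and (C2), we may identify $z_f$ with the class of $\omega$ in $E(\Pi_f)$. Let $\Phi_f\in\CH_f$ be the tensor product of the new vector and the vector of weight zero in $W_k$. It is fixed by $\diag(\Z_p^\times,1)$, so evaluation at $\Phi_f$ is a linear form $e$ on $E(\Pi_f)$. The number $\Phi_f(D)(1)$ is the plus part of the integral of $f(y)y^{k/2-1}dy$ over $D$, divided by a period. Hence $e(\omega)$ is a non-zero multiple of $L(f,k/2)$.

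The operator $W$ is $\pm1$ on $\Pi_f$, so $\iota=Ww$ has two eigenlines on $E(\Pi_f)$. Since $w_N$ exchanges $0$ and $\infty$, we have $\iota\omega=-\omega$. Let $Np^n$ be the level of $f$. The substitution $y\mapsto-1/(Np^ny)$ shows that $W\circ\mat0{-1}{Np^n}0$ multiplies $\Phi_f$ by $-\eps(f)=-1$. So $e$ vanishes on the $+1$-eigenline of $\iota$. If $e\neq0$, then $e$ is injective on the $-1$-eigenline, and the lemma follows.

It remains to show that $e\neq0$. By \cite[Thm.~B]{FH} there is an even quadratic character $\chi$, of conductor $c$ prime to $Np$, with $\chi(p)=1$ and $L(f\otimes\chi,k/2)\neq0$. The function $x\mapsto\Phi([\infty]-[x])\bigl(\mat1x01\bigr)$ on $\Q$ is invariant under translation by $\Z[1/p]$. So, as $\chi(p)=1$, the functional
$$
\omega_\chi(\Phi)=\sum_{b\bmod c}\chi(b)\,\Phi([\infty]-[b/c])\bigl(\mat1{b/c}01\bigr)
$$
is $a$-invariant. By Birch's formula, $e(\omega_\chi)$ is a non-zero multiple of $L(f\otimes\chi,k/2)$.
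\end{proof}

\subsection{From level $Np^n$ to level $N$}

\begin{lem}\label{lower}
Let $Q$ be a finitely generated $\Lambda$-module that is not torsion. There are an integer $r$ and a finitely generated torsion module $Q'$ such that for all even $k$
$$
r\dim\Hom_K(W_k,Q^*)\geq k-1-\dim\Hom_K(W_k,Q'^*).
$$
\end{lem}

\begin{proof}
There is a non-zero $\Lambda_2$-linear map $Q\rightarrow\Lambda_2$, and hence by coinduction a non-zero $\Lambda$-linear map $Q\rightarrow\Lambda$. The images of all such maps span a non-zero two-sided ideal $I$, which is a quotient of some $Q^r$. The group $K$ has no non-trivial finite normal subgroup, so $\Lambda/p$, and with it $\Lambda$, is a prime ring \cite[Thm.~A]{AB}. By Goldie's theorem $I$ contains a regular element, so $Q'=\Lambda/I$ is torsion. Now use $\dim\Hom_K(W_k,\Lambda^*)=k-1$.
\end{proof}

\begin{prop}\label{descent}
Suppose $\CB(N,p)$ is not thin. Then it has a subset $\Sigma$, not thin, with the following property. For large $X$ there are $\gg X^2$ newforms $f$ of level $N$, weight at most $X$, and root number $+1$ with $\CH_f\subset\CH(\Sigma)$, and all but $O(X)$ of them are exceptional.
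\end{prop}

\begin{proof}
Choose a subset of $\CB(N,p)$ that is not thin and on which $W$ has a constant eigenvalue. Among the closed subsets of $\mathrm{Spec}\,\T$ that meet it in a set that is not thin, choose a minimal one, and let $\Sigma$ be the intersection. By minimality the closed set is $\mathrm{Spec}\,\T/\grq$ for a prime $\grq$, and for each $t\notin\grq$ the set $\Sigma'=\{f\in\Sigma:t(f)=0\}$ is thin. In particular $\Sigma$ is dense in $\mathrm{Spec}\,\T/\grq$.

Let $t\notin\grq$. It has dense image on $\CH(\Sigma\setminus\Sigma')$, so it is injective on $M(\Sigma\setminus\Sigma')$ and has torsion cokernel there. The surjection $M(\Sigma)\rightarrow M(\Sigma\setminus\Sigma')$ has torsion kernel. Therefore
\begin{equation}\label{tors}
M(\Sigma)/tM(\Sigma)\ \text{is torsion for every $t\notin\grq$.}
\end{equation}

The space $\CH(\Sigma)$ is killed by $\grq$ and by the trace maps to lower tame levels, and $W$ acts on it by a scalar. So, apart from an Eisenstein subspace of bounded dimension, $\Hom_K(W_k,\CH(\Sigma))$ has a basis indexed by newforms $f$ of level $N$ with $x_f(\grq)=0$. Their root number is $+1$ for $k$ in one even class modulo $4$. Summing over this class, Lemmas \ref{lower} and \ref{count} give $\gg X^2$ such forms.

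By Hida's theory only $O(X)$ of these forms are ordinary at $p$, and for the others $\rho_f|_{G_\Qp}$ is irreducible. Reducibility is a closed condition on the pseudocharacter. So there is a $t\notin\grq$ such that $\rho_f|_{G_\Qp}$ is irreducible whenever $x_f(\grq)=0$ and $t(f)\neq0$.

Let $g_1,\dots,g_r$ be topological generators of $G_\Qp$, and put $V=\cV(M)/\grq\cV(M)$. Let $P$ be the cokernel of the map $V\rightarrow V^r$, $v\mapsto((g_i-1)v)_i$. The values at the $g_i$ of a cocycle representing $z$ define an element $y\in P$, and $z_f=0$ exactly when $y$ vanishes in the fiber of $P$ at $x_f$. By Proposition \ref{LL}, $P$ is finitely generated over the domain $\T/\grq$. So after replacing $t$ by a multiple, $P[1/t]$ is free. By Lemma \ref{criterion}, $y$ vanishes at every $f\in\Sigma$ with $t(f)\neq0$. These points are dense, so $y=0$ in $P[1/t]$. Applying Lemma \ref{criterion} again, every $f$ with $\eps(f)=+1$, $x_f(\grq)=0$, and $t(f)\neq0$ is exceptional. By \eqref{tors} and Lemma \ref{count}, only $O(X)$ of the forms counted above have $t(f)=0$.
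\end{proof}

\subsection{Level one}

\begin{prop}\label{base}
The set $\CB(1,2)$ is thin.
\end{prop}

\begin{proof}
Let $K'\subset\PGL_2(\Z_2)$ be the image of the group of $g\equiv1$ modulo $2$ with $\det g\equiv1$ modulo $4$. It is a pro-$2$ group of index $12$. An element of order $2$ would have trace zero, and hence determinant $-1$ modulo $4$. So $K'$ is torsion-free, and $\Z_2[\![K']\!]$ is a noetherian domain \cite[Thm.~C]{AB}.

The group $\PGL_2(\Z)$ maps onto $K/K'$ with kernel $\Gamma(2)/\{\pm1\}$, which is generated by $\gamma=\mat1201$ and $\gamma'=\mat1021$. The cusps $\infty,0,-1$ represent its three orbits on $\mathbb P^1(\Q)$. Put $D=[\infty]-[-1]$ and $D'=[0]-[-1]$. Then
$$
(\gamma-1)D=[-1]-[1]=(\gamma'-1)D',
$$
and both $\gamma$ and $\gamma'$ take $-1$ to $1$. It follows that $D$ and $D'$ generate $\Delta$ over $\Gamma(2)$. So the module dual to $\CH$ has two generators over $\Z_2[\![K']\!]$ and a non-trivial relation between them. Its rank is thus at most one.

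Suppose $\CB(1,2)$ is not thin, and let $\Sigma$ be as in Proposition \ref{descent}. Then $M(\Sigma)$ has rank one, so $\CH/\CH(\Sigma)$ is dual to a torsion module. By Lemma \ref{count}, all but $O(X)$ newforms of level one and weight at most $X$ have $\CH_f\subset\CH(\Sigma)$. So only $O(X)$ of them have non-zero central value. But Luo \cite{Lu} proved that for large $k$ divisible by $4$ there are $\gg k$ newforms of level one and weight $k$ with non-zero central value.
\end{proof}

\subsection{Finishing the proof of Theorem \ref{thmA}}
Consider the statement:
\begin{equation}
\text{there are $O(X)$ exceptional newforms of level $N$ and weight at most $X$.}\tag{few$_N$}
\end{equation}
By Proposition \ref{descent}, (few$_N$) implies that $\CB(N,p)$ is thin for every prime $p\nmid N$. By Lemma \ref{count}, if $\CB(N,p)$ is thin then (few$_{Np^n}$) holds for every $n\geq0$. So Proposition \ref{base} gives (few$_1$), and induction on the number of prime factors gives (few$_N$) for every $N$. Hence $\CB(N,p)$ is always thin, and Theorem \ref{thmA} follows from Theorem \ref{thmB}.

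Theorem A$'$ follows from Theorem \ref{thmA} and \cite[Thm.~14.2]{Ka}, since a finite set of newforms has bounded level.

\section{A remark on weight two}\label{weighttwo}

We expect Theorem \ref{thmA} to hold for every even $k$. For $k=2$ it would imply that the abelian variety attached to $f$ has finite Mordell--Weil and Tate--Shafarevich groups for all but finitely many non-CM $f$ of level $Np^n$ and root number $+1$. Our proof does not give this.

The results of Section \ref{BimpliesA} treat all weights at once. What they leave open is that one of the finitely many curves containing $\CB(N,p)$ has $2$ as a rich weight but has only finitely many rich weights. With a single weight, Lemma \ref{roots} bounds the number of roots of unity needed to express $a_\ell(f)$ only by a power of $\ell$. The final step of the proof of Theorem \ref{thmB} needs a bound independent of $\ell$, and we know how to obtain one only by comparing weights.

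\end{document}
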